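\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,tabularx}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\sss}{\mathbb{S}}
\newcommand{\ttt}{\mathbb{T}}
\newcommand{\nn}{\mathcal{N}}
\newcommand{\ww}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}

\begin{document}

\title{Exponentially many periodic orbits for geodesible vector fields on closed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A. Rechtman proved that a real analytic geodesible vector field on a closed oriented 3-manifold has a periodic orbit, unless the manifold is a torus bundle. We prove that it has positive topological entropy, and hence exponentially many periodic orbits, unless the manifold is a graph manifold. The same holds for $C^\infty$ geodesible vector fields if every embedded sphere separates. No invariant volume and no nondegeneracy are assumed. Conversely, every graph manifold carries a $C^\infty$ geodesible vector field with finitely many periodic orbits. Under the same hypotheses we determine which links of periodic orbits force infinitely many others.
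\end{abstract}

\section{Introduction}

A non singular vector field on a closed 3-manifold can have no periodic orbit \cite{Ku}. We ask how many it must have when its orbits are geodesics. Unless we say otherwise, 3-manifolds are connected and oriented, and vector fields are non singular and of class $C^\infty$.

\begin{definition}
A vector field $X$ on a closed manifold $M$ is geodesible if its orbits are geodesics of some Riemannian metric. It is a real analytic geodesible vector field if both $X$ and the metric are real analytic.
\end{definition}

We rescale $X$ to unit length, which affects neither its orbits nor the vanishing of its entropy. The dual 1-form $\alpha$ then satisfies
\begin{equation}\label{geod}
\alpha(X)=1,\qquad \iota_Xd\alpha=0,
\end{equation}
and the existence of such a form characterizes geodesible vector fields. Rechtman \cite[Theorem B]{Re} proved that a real analytic geodesible vector field has a periodic orbit if $M$ is not a torus bundle over the circle.

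A compact 3-manifold is a {\it graph manifold} if it can be cut along disjoint tori into products of a surface with a circle. By geometrization and \cite{Gr,So}, a compact 3-manifold with empty or toral boundary is a graph manifold if and only if none of its prime summands has a hyperbolic piece, if and only if its simplicial volume is zero. Our main results are the following.

\begin{Theorem}\label{A}
Let $X$ be a geodesible vector field on a closed 3-manifold $M$ that is not a graph manifold. Assume that $X$ is real analytic, or that every embedded sphere in $M$ separates. Then the topological entropy $h$ of $X$ is positive. Moreover, for some $c>0$ and all large $T$, there are at least $c\,e^{hT}/T$ periodic orbits of period at most $T$.
\end{Theorem}

\begin{Theorem}\label{B}
Let $P$ be a link, possibly empty, in a closed 3-manifold $M$.
\begin{itemize}
\item[(i)] If the exterior of $P$ is a graph manifold, there is a $C^\infty$ geodesible vector field on $M$ with zero entropy and finitely many periodic orbits, among which are the components of $P$.
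\item[(ii)] Otherwise, let $X$ be a geodesible vector field having the components of $P$ as periodic orbits. If $X$ is real analytic, or if every embedded sphere in $M$ separates, the conclusions of theorem \ref{A} hold.
\end{itemize}
\end{Theorem}

Thus a closed irreducible 3-manifold carries a geodesible vector field with finitely many periodic orbits exactly when it is a graph manifold. On $\sss^3$, a geodesible vector field with a periodic orbit that is a hyperbolic knot has exponentially many periodic orbits.

The table places these statements among the earlier ones.

\medskip
\noindent{\small
\begin{tabularx}{\textwidth}{|p{2.7cm}|X|X|}
\hline
$X$ & {\bf One periodic orbit} & {\bf Infinitely many}\\ \hline
Reeb & (1) On every $M$. & (2) Positive entropy if $M$ is not a graph manifold.\\ \hline
Geodesible, volume preserving & (3) If $M$ is not a torus bundle. & (4) Under a nondegeneracy assumption, the exceptions are classified.\\ \hline
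Geodesible & (5) If $X$ is $C^\omega$ and $M$ is not a torus bundle. & Theorems \ref{A} and \ref{B}.\\ \hline
\end{tabularx}}
\medskip

Result (1) is due to C. H. Taubes \cite{Ta}. Result (3) is due to M. Hutchings and Taubes \cite{HT}, see also \cite{Re}, and was recently extended to Euler fields \cite{Eu}. Result (4) is due to R. Cardona and Rechtman \cite{CR}, and (5) is the theorem recalled above. The closest to ours is (2). It was proved for nondegenerate contact forms by V. Colin, P. Dehornoy and Rechtman \cite{CDR}, and recently in general by D. Cristofaro-Gardiner and O. Edtmair; see \cite{BS} and the account in \cite{Fo}. Links that force entropy of Reeb flows are studied in \cite{AP}, and H. Geiges, J. Hedicke and M. Sa\u{g}lam showed that integrable Reeb flows exist exactly on graph manifolds \cite{GHS}.

For a general geodesible vector field, $\alpha\wedge d\alpha$ changes sign along an invariant set that may be very irregular, and the flow may be dissipative. We do not reduce the problem to the Reeb case, and we use none of (1)--(5). The main tool is an estimate for the Thurston norm $\|\cdot\|$ of \cite{Th}, which we regard on $H_2$ or on $H^1$ by Poincar\'e duality.

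\begin{Theorem}\label{C}
Let $X$ be a geodesible vector field on a closed 3-manifold $M$. Assume that every embedded sphere separates or, more generally, that condition {\rm (S)} of section \ref{sgeod} holds. There is a constant $C$ such that, for every connected cover $Y\to M$ of finite degree $d$ and every closed 1-form $\theta$ on $Y$,
$$
\|[\theta]\|\leq C\,d\,\max_Y|\theta(X)|.
$$
\end{Theorem}

To prove it we approximate $n\,d\alpha$ by a difference of two links, whose union bounds surfaces transverse to a nearby flow. This follows ideas of S. Schwartzman \cite{Sc} and D. Sullivan \cite{Su}, and the construction of Birkhoff sections from equidistributed orbits in \cite{CDHR}. We regard these surfaces as cobordisms from one link to the other, and apply the Bennequin inequality in a symplectic manifold built from taut foliations. P. Kronheimer used such manifolds to bound the genus of surfaces by the Thurston norm \cite{Kr}. Finally we show that zero entropy produces classes that violate theorem \ref{C}.

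Section \ref{sgeod} contains the basic properties of geodesible vector fields and the examples. Sections \ref{slinks} and \ref{scob} construct the links and the cobordisms. Theorem \ref{C} is proved in section \ref{snorm}, and theorems \ref{A} and \ref{B}(ii) in section \ref{sorbits}.

\section{Geodesible vector fields}\label{sgeod}

Let $(X,\alpha)$ satisfy (\ref{geod}). The flow $\phi_t$ of $X$ preserves $\alpha$. We orient $\xi=\ker\alpha$ so that $X$ is a positive normal, and fix a closed 2-form $\kappa$ representing its Euler class $e(\xi)$. Choose a volume form $\mu$ and write
$$
\alpha\wedge d\alpha=f\mu,\qquad U_\pm=\{\pm f>0\}.
$$
Since $f\mu$ is invariant, $Xf=-f\operatorname{div}X$. The open sets $U_\pm$ are invariant, and so are the measures $m_\pm$ obtained by restricting $|f|\mu$ to them. For every 1-form $\lambda$ we have $\lambda\wedge d\alpha=\lambda(X)\,\alpha\wedge d\alpha$, hence
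\begin{equation}\label{current}
\int\lambda(X)\,dm_+-\int\lambda(X)\,dm_-=\int_M\lambda\wedge d\alpha .
\end{equation}
The two closed currents $\lambda\mapsto\int\lambda(X)\,dm_\pm$ therefore have the same homology class $\varrho\in H_1(M;\rr)$.

\begin{definition}
We say that condition {\rm (S)} holds if $\varrho$ has zero intersection number with every spherical class, that is, with the image of $\pi_2(M)\to H_2(M)$.
\end{definition}

The spherical classes are generated by the spheres of the $\sss^1\times\sss^2$ summands in any prime decomposition. Hence (S) holds if every embedded sphere separates. It also holds if $f$ does not change sign, since then $\varrho=0$.

We now give the examples. They combine gradient flows with the $\ttt^2$-invariant models familiar from \cite{CV}.

\begin{proof}[Proof of theorem \ref{B}(i)]
Write $M$ as a union of blocks $\Sigma_i\times\sss^1$, with $\partial\Sigma_i\neq\emptyset$, joined by collars $\ttt^2\times[0,1]$ through linear gluing maps. We arrange that each component of $P$ is the core of a block $\dd^2\times\sss^1$. Let $Z_i$ be the gradient of a Morse function on $\Sigma_i$, pointing outward along the boundary and radial on the discs. On the block set $X=\partial_s+Z_i$ and $\alpha=ds$, where $s\in\sss^1$.

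On a collar, with coordinate $t\in[0,1]$, we take $X=v(t)+a(t)\partial_t$ and $\alpha=\lambda(t)$, where $v(t)$ and $\lambda(t)$ are a constant vector field and a constant 1-form on $\ttt^2$. Equations (\ref{geod}) become
$$
\lambda(v)=1,\qquad \lambda'(v)=0,\qquad a\lambda'=0.
$$
The blocks prescribe $(\lambda,v,a)=(\lambda_0,v_0,1)$ near $t=0$ and $(\lambda_1,v_1,-1)$ near $t=1$. Choose independent vectors $u_0,u_1$ of irrational slope with $\lambda_0(u_0)=\lambda_1(u_1)=1$, and let $\lambda_*$ be the form with $\lambda_*(u_0)=\lambda_*(u_1)=1$. On five consecutive closed intervals, interpolate smoothly along the straight segments
$$
(\lambda_0,v_0)\to(\lambda_0,u_0)\to(\lambda_*,u_0)\to(\lambda_*,u_1)\to(\lambda_1,u_1)\to(\lambda_1,v_1).
$$
Let $a$ vanish exactly on the second and fourth intervals. The three equations hold. The recurrent orbits are the finitely many circles over the zeros of the $Z_i$, and the orbits of irrational linear flows on tori. The entropy is zero by the variational principle.
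\end{proof}

\section{Approximation by fibered links}\label{slinks}

In this section and the next two, $C$ and the constants in $O(\cdot)$ depend only on $(M,X,\alpha)$ and on choices made once on $M$.

Let $L_n$ be a link of periodic orbits of a vector field $X_n$, oriented by the flow. We denote by $M_n$ the compact manifold obtained by replacing each point of $L_n$ with its circle of normal directions. These circles are the {\it meridians}, and we orient them by the right-hand rule. The field $X_n$ extends smoothly to $M_n$. Its flow permutes the meridians and preserves their orientation.

\begin{proposition}\label{approx}
Assume that {\rm (S)} holds and that $d\alpha$ is not identically zero. There is a sequence of integers $n\to\infty$, eventually divisible by any given integer, and there are vector fields $X_n$ converging uniformly to $X$, non empty links $L_n=L_n^+\sqcup L_n^-$ of periodic orbits of $X_n$, and closed 1-forms $\eta_n$ on $M_n$, such that:
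\begin{itemize}
\item[(i)] the sum of the periods of $L_n$ is $O(n)$, and $L_n^+$, $L_n^-$ have the same class in $H_1(M;\zz)$, which has zero intersection with spherical classes;
\item[(ii)] $\eta_n$ has integer periods, and on each meridian of $L_n^\pm$ the form $\pm\eta_n$ is positive with integral one;
\item[(iii)] $\eta_n(X_n)/n$ converges uniformly to $1$;
\item[(iv)] $\int_{M_n}\eta_n\wedge\kappa=O(n)$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf The links.} Choose finitely many disjoint flow boxes $B_i=[-2,2]^2\times[-\tau,2\tau]$, with coordinates $(x,y,t)$ and $X=\partial_t$, such that every orbit meets the interior of the union $S$ of the squares $[-1,1]^2\times\{0\}$. Fix a metric that is Euclidean on the boxes. The first return map $\Pi:S\to S$ is a Borel bijection with bounded return time. It preserves the measure $|d\alpha|$, and $m_\pm$ is the suspension of the restriction of this measure to $U_\pm$.

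Given $\delta>0$, cut $S$ into square cells of side less than $\delta$. Up to a null set, partition $S\cap(U_+\cup U_-)$ into finitely many Borel sets $E_k$ of measure $w_k>0$ with these properties: $E_k$ lies in $U_+$ or in $U_-$; each of $E_k$ and $\Pi(E_k)$ lies in an open cell; the return time varies by less than $\delta$ on $E_k$. The orbit arcs from $p$ to $\Pi(p)$, for $p\in E_k$, are $O(\delta)$-close to each other. Extended to the centers of the cells, they define for small $\delta$ a single homotopy class of paths $e_k$. By invariance of $|d\alpha|$, the two chains
$$
\sum_{E_k\subset U_+}w_ke_k,\qquad \sum_{E_k\subset U_-}w_ke_k
$$
are cycles, and both represent $\varrho$.

To require that two such chains be cycles, be homologous, and have zero intersection with spherical classes is to impose rational homogeneous linear equations on the weights. So there is a solution $n_k/n$, with $n_k$ and $n$ integers, such that $|n_k/n-w_k|<\delta w_k$. Multiplying all these integers by a common factor, we make $n$ as divisible as we wish and the two integral cycles homologous over $\zz$.

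Choose $n_k$ {\it departure points} in each $E_k$, and call their images under $\Pi$ {\it arrival points}. For a generic choice, the departure points of a cell have distinct $x$-coordinates and its arrival points have distinct $y$-coordinates. In each cell, and for each sign, there are as many arrival points as departure points. Choose a bijection between them.

We add to $X$ a horizontal field of size $O(\delta)$, supported in the sets $(\text{open cell})\times(0,\tau)$, that carries each arrival point to its departure point. For $t<\tau/2$ it is parallel to $\partial_x$ and adjusts the $x$-coordinates. This is possible because the points lie on distinct lines $y=\text{const}$. For $t>\tau/2$ it is parallel to $\partial_y$ and adjusts the $y$-coordinates. Call the resulting field $X_n$. The chosen arcs close up into links $L_n^\pm$. Letting $\delta\to0$ we obtain (i), and the time measure of $L_n^\pm$ divided by $n$ converges weakly to $m_\pm$.

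Consider two orbits of $X_n$ in a box $B_i$, and the vector that joins their points of equal height. One of its coordinates is constant for $t<\tau/2$, and the other for $t>\tau/2$. Hence:
\begin{itemize}
\item[(W)] between any two heights, the argument of this vector changes by at most $2\pi$.
\end{itemize}

{\bf An angular form.} The measures $m_\pm$ have bounded densities. We can therefore choose $r=r_n\to0$ so slowly that $r\geq\max|X_n-X|$ and that $L_n$ spends time at most $Cnr^3$ in any ball of radius $r$.

Let $\nu=X^\perp$, and let $D_p$ be the image under $\exp_p$ of the disc in $\nu_p$ of a fixed small radius. For large $n$ the link $L_n$ is uniformly transverse to these discs. Write the points of $L_n\cap D_p$ as $\exp_p v_a(p)$, and put $\sigma_a=\pm1$ for the points of $L_n^\pm$. The $v_a$ are smooth local sections of $\nu$ with bounded first derivatives. The arcs of duration $r$ that start at these points are disjoint. Thus, for each fixed $K$,
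\begin{equation}\label{count}
\#\{a:\ |v_a(p)|\leq Kr\}=O(nr^2).
\end{equation}

Let $\vartheta$ be a connection form on the unit circle bundle of $\nu$, with integral one on the fibers and equal to $d\arg/2\pi$ over the boxes. Let $\rho$ be a cutoff function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. On $M\setminus L_n$ define
$$
\beta=\sum_a\sigma_a\,\rho(|v_a|/r)\,(v_a/|v_a|)^*\vartheta .
$$
Near a point of $L_n$ exactly one $v_a$ vanishes, and it does so transversally. So $\beta$ extends smoothly to $M_n$, and on the meridians it behaves as required in (ii). Each term is bounded by $C/|v_a|$, and integration along $L_n$ gives $\|\beta\|_{L^1}=O(nr)$.

The form $d\vartheta$ comes from $M$, and $\rho$ is constant near $0$. Hence $d\beta=-n\Phi_n$ on $M\setminus L_n$, where $\Phi_n$ is a smooth closed 2-form on $M$. Each term of $d\beta$ is $O(r^{-2})$, so $|\Phi_n|\leq C$ by (\ref{count}). For a 1-form $\lambda$ on $M$, Stokes' formula gives
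$$
\int_M d\lambda\wedge\beta=\int_{L_n^+}\lambda-\int_{L_n^-}\lambda-n\int_M\lambda\wedge\Phi_n .
$$
Thus $\Phi_n$ is exact, and by (\ref{current}) it converges weakly to $d\alpha$. The coexact primitives of $\Phi_n-d\alpha$ are bounded in $W^{1,4}$, so they are precompact in $C^0$, and their only possible limit is zero. We obtain $\Phi_n=d\lambda_n$ with $\lambda_n\to\alpha$ uniformly.

The form $\eta_n'=\beta+n\lambda_n$ is closed on $M_n$. Since $L_n^+-L_n^-$ is null-homologous over $\zz$, some integral class has the same periods on the meridians. The difference comes from $H^1(M;\rr)$, and can be reduced modulo $H^1(M;\zz)$. After adding to $\lambda_n$ a closed form of size $O(1/n)$, we may assume that $\eta_n'$ has integer periods.

{\bf Positivity along the flow.} We claim that $\int_\gamma\beta=O(nr^2)$ for every orbit segment $\gamma$ of $X_n$ of duration one in $M\setminus L_n$. Along $\gamma$, the covariant derivative of $v_a$ satisfies
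$$
|\dot v_a|\leq C\big(|v_a|+|X_n-X|(\gamma)+|X_n-X|(\exp_\gamma v_a)\big)\leq C(|v_a|+r).
$$
So the derivative of $\rho(|v_a|/r)$ is bounded. By Gronwall's lemma, a section with $|v_a|\leq r$ at some time has $|v_a|=O(r)$ all along $\gamma$. By (\ref{count}), only $O(nr^2)$ terms contribute.

For one of these terms, let $\Theta$ be a primitive of $(v_a/|v_a|)^*\vartheta$ along $\gamma$. When $\gamma$ is outside the smaller boxes $[-\frac32,\frac32]^2\times[-\frac\tau2,\frac{3\tau}2]$ we have $|\dot v_a|\leq C|v_a|$, so $|\dot\Theta|\leq C$. The segment visits these boxes a bounded number of times, and by (W) the oscillation of $\Theta$ during a visit is at most one. Hence $\Theta$ has bounded oscillation. Integration by parts gives $|\int\rho\,d\Theta|\leq C$, and the claim follows.

It follows that $\int_\gamma\eta_n'=n(1+o(1))$ uniformly in $\gamma$, and by continuity this also holds in $\partial M_n$. Let $\eta_n$ be the average of the pullbacks of $\eta_n'$ by the flow of $X_n$ over the time interval $[0,1]$. It satisfies (ii) and (iii). The difference $\eta_n-\eta_n'$ is exact and $\kappa$ pulls back to zero on $\partial M_n$. Therefore $\int\eta_n\wedge\kappa=\int\eta_n'\wedge\kappa=O(n)$.
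\end{proof}

\section{Cobordisms between transverse links}\label{scob}

We call an oriented link {\it transverse} if $\alpha$ is positive on it. Its normal bundle is then identified with $\xi$. A {\it cobordism} from a transverse link $L$ to a transverse link $L'$ is a compact oriented surface $G$ properly immersed in $[0,1]\times M$, a product near the ends, with boundary $\{1\}\times L'-\{0\}\times L$. Let $\nn G$ be the normal bundle of the immersion. Given a nowhere zero section $v$ of $\xi$ along $\partial G$, define the {\it defect}
$$
\Delta(G)=\chi(G)+e(\nn G,v)-e(\xi|_G,v),
$$
where $e(\cdot,v)$ is the relative Euler number. It does not depend on $v$, and it is additive under concatenation and union. It vanishes in the following two cases.
\begin{enumerate}
\item $G$ is the trace of a homotopy through curves on which $\alpha$ is positive. Then $\chi(G)=0$ and $\nn G\simeq\xi|_G$.
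\item $G$ is the saddle that inserts a positive half twist between two parallel strands. For $v$ constant near the strands, the saddle contributes $-1$ to $\chi$ and $+1$ to $e(\nn G,v)$, the latter being the change in writhe.
\end{enumerate}

Our surfaces have many double points, and it is important to count them in groups.

\begin{definition}
A cluster of size $j$ is a chart $\dd^2\times\dd^2$ in which $G$ consists of the graphs of $j$ maps $\dd^2\to\operatorname{int}\dd^2$, oriented by the first factor and disjoint over $\partial\dd^2$. A cobordism $G$ has complexity at most $K$ if it is embedded outside disjoint clusters of total size at most $K$, has at most $K$ components, and satisfies $|\Delta(G)|\leq K$ and $|\int_G\kappa|\leq K$.
\end{definition}

The surface meets the boundary of a cluster in the closure of a pure braid with $j$ strands. Complexity is subadditive under concatenation.

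A {\it $\delta$-curve} is a smooth map $\gamma$ from a finite union of circles $\rr/T_i\zz$ to $M$ with $|\dot\gamma-X|<\delta$. We put $|\gamma|=\sum T_i$, and we call $\gamma$ a {\it $\delta$-link} if it is an embedding. For small $\delta$ the $T_i$ are bounded below, so there are $O(|\gamma|)$ components.

\begin{proposition}\label{return}
There is $\delta_0>0$ such that any two $\delta_0$-links $\gamma,\gamma'$ with the same class in $H_1(M;\zz)$ are joined by a cobordism of complexity $O(|\gamma|+|\gamma'|)$.
\end{proposition}

We begin with the case of nearby links.

\begin{lemma}\label{near}
There is $\delta_1>0$ such that two $\delta_1$-links $\gamma,\gamma'$ with the same domain, at uniform distance less than $\delta_1$, are joined by a cobordism of complexity $O(|\gamma|)$.
\end{lemma}

\begin{proof}
In a flow box with coordinates $(z,t)\in\rr^2\times\rr$, a {\it lens} is a set $\{|t|\leq a^2-|z|^2\}$. Away from its rim $\{|z|=a,\ t=0\}$ it is foliated by the discs $t=u(a^2-|z|^2)$, $u\in[-1,1]$. For small $\delta$, a $\delta$-curve that avoids the rim crosses these discs transversally, from the bottom one to the top one, and it does so $O(|\gamma|)$ times.

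Cover $M$ by the interiors of lenses $K_1,\dots,K_l$, and take a subordinate partition of unity $\psi_1,\dots,\psi_l$. Write $\gamma'=\exp_\gamma w$ and set
$$
\gamma_j=\exp_\gamma(c_jw),\qquad c_j=(\psi_1+\dots+\psi_j)\circ\gamma .
$$
Both $w$ and its derivative are $O(\delta_1)$. Linear interpolation from $c_{j-1}$ to $c_j$ therefore gives a homotopy from $\gamma_{j-1}$ to $\gamma_j$ through $O(\delta_1)$-curves. For small $\delta_1$ it moves points only within a compact subset of the interior of $K_j$. Keeping the functions $c_j$ fixed, perturb $\gamma$ and $\gamma'$ by small isotopies so that every $\gamma_j$ is embedded and avoids the rims.

The trace of the $j$-th homotopy is a product outside $[0,1]\times K_j$. Inside, it consists of $O(|\gamma|)$ graphs over the square of coordinates $(s,u)$, where $s$ is the homotopy parameter. They form one cluster. The trace has zero defect and $O(|\gamma|)$ components, and its projection to $M$ has area $O(|\gamma|)$. Concatenate these $l$ traces with those of the two small isotopies.
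\end{proof}

\begin{proof}[Proof of proposition \ref{return}]
{\bf A finite graph.} Choose $\tau_1$ much smaller than $\delta_1$, and a finite set $V\subset M$ that is $\sigma$-dense, with $\sigma$ much smaller than $\tau_1\delta_1$. For $p,q\in V$, consider the paths $[0,\tau_1]\to M$ from $p$ to $q$ whose velocity is at distance less than $\delta_1/2$ from $X$ and equals $X$ near the ends. If there is such a path, choose one whose interior avoids $V$ and call it an edge. This defines a finite directed graph. Let $z_1,\dots,z_b$ be its simple directed cycles. For $c\in\mathbb N^b$, a {\it model link of type $c$} is a $\delta_1$-link at uniform distance less than $\delta_1/2$ from the union of $c_i$ copies of each $z_i$. Lemma \ref{near} applies to any two model links of the same type.

Let $\gamma$ be a $\delta_0$-link, with $\delta_0$ much smaller than $\delta_1$. Rescale the time on each component by a factor $1+O(\tau_1)$, so that its period is a multiple of $\tau_1$. Points of $V$ within $\sigma$ of $\gamma(i\tau_1)$ and $\gamma((i+1)\tau_1)$ are joined by an edge. Thus $\gamma$ is close to a union of closed edge paths with $O(|\gamma|)$ edges. By lemma \ref{near} we may replace $\gamma$ by a small embedded perturbation of this union. We take its strands to be vertical in a fixed small flow box around each vertex.

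The same edges, counted with multiplicity, can be regrouped into simple cycles $\sum c_iz_i$, with $\sum c_i=O(|\gamma|)$. The two groupings differ at each vertex by a permutation of the strands through it. A permutation of $k$ strands is a product of fewer than $k$ transpositions. We realize each of them by a positive half twist along a horizontal arc that avoids the other strands. If the strands are close enough to the vertex, the inserted braids are so thin that all the links involved are $\delta_1$-links. We get an embedded cobordism of defect zero to a model link of type $c$. It has $O(|\gamma|)$ components. It is a product outside the flow boxes, where $\kappa$ is exact, so the integral of $\kappa$ over it is $O(|\gamma|)$.

Performing these steps in the opposite order, we go from a model link of some type $c'$ to $\gamma'$. It remains to join the types $c$ and $c'$.

{\bf Finitely many cobordisms.} The pairs $(c,c')\in\mathbb N^{2b}$ such that $\sum c_i[z_i]=\sum c_i'[z_i]$ in $H_1(M;\zz)$ form a monoid, which is finitely generated by Gordan's lemma. For each non zero generator fix an embedded cobordism $G_j$ between model links of the corresponding types. We may assume that the $G_j$ have disjoint ends and meet in finitely many transverse double points. Fix a section of each $\nn G_j$ that is a product near the ends and has finitely many zeros, away from the ends and from the double points.

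Write our pair $(c,c')$ as a sum of generators with multiplicities $k_j$, so that $\sum k_j=O(|\gamma|+|\gamma'|)$. Take $k_j$ copies of $G_j$, pushed off along distinct small multiples of its section. Their union is embedded except near the zeros and the double points. Near a zero the $k_j$ sheets form a cluster. At a point of $G_i\cap G_j$ there is a linear map to $\rr^2$ that restricts to an orientation preserving isomorphism on both tangent planes. So the $k_i+k_j$ sheets form a cluster there too. The number of clusters is bounded, and each copy makes a bounded contribution to $\Delta$, to $\int\kappa$ and to the number of components. The union has complexity $O(\sum k_j)$. Two more applications of lemma \ref{near} finish the proof.
\end{proof}

\section{An estimate for the Thurston norm}\label{snorm}

A {\it weak filling} is a compact connected symplectic 4-manifold $W$ with a positive cooriented contact structure $\zeta$ on $\partial W$, on which the symplectic form is positive. The boundary may be disconnected. Let $\Sigma$ be a properly immersed oriented surface whose boundary is a link positively transverse to $\zeta$. A nowhere zero section $v$ of $\zeta$ along $\partial\Sigma$ trivializes both $\nn\Sigma$ and the determinant line of $TW$ there. Put
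$$
\Delta_W(\Sigma)=\chi(\Sigma)+e(\nn\Sigma,v)-c_1(TW|_\Sigma,v).
$$
For an embedded surface the last two terms form the self-linking number $\operatorname{sl}$ of the boundary. We use two known results.

\begin{theorem}[Kronheimer, Mrowka, Rollin]\label{benn}
If $\Sigma$ is embedded, has $q$ components and has non empty boundary, then $\Delta_W(\Sigma)\leq 2q-2$.
\end{theorem}

Indeed, \cite[Theorem 1.1]{KM} and the main theorem of \cite{MR} give $\chi+\operatorname{tb}+|\operatorname{rot}|\leq0$ for a connected surface bounded by a Legendrian knot. By Legendrian approximation, $\chi+\operatorname{sl}\leq0$ for a transverse knot. To reduce to this case, attach Weinstein 1-handles until $\partial W$ is connected. Join the components of $\Sigma$ by $q-1$ tubes, each of which lowers $\Delta_W$ by two. Then join the components of $\partial\Sigma$ by positive half twists in a collar, which does not change $\Delta_W$.

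\begin{theorem}[Gabai, Eliashberg, Thurston]\label{taut}
Let $Y$ be closed and irreducible with $b_1(Y)>0$, and let $c\in H_2(Y;\zz)$. Then $[-1,1]\times Y$ has the structure of a weak filling with $\langle c_1,c\rangle=-\|c\|$.
\end{theorem}

Here one applies the construction of \cite{ET} to a taut foliation for which a norm minimizing surface is a union of leaves \cite{Ga}, or to any taut foliation if $c=0$. The regularity of Gabai's foliations is sufficient by \cite{Bo,KR}.

\begin{proposition}\label{stack}
Let $Y$ be a finite cover of $M$ each of whose prime summands is either $\sss^1\times\sss^2$ or irreducible with $b_1>0$. Let $L\subset Y$ be a transverse link, possibly empty, with zero intersection with spherical classes. Let $H$ be a cobordism from $L$ to itself with $q$ components, embedded outside disjoint clusters of total size $m$. If $c\in H_2(Y;\zz)$ is the class of its projection to $Y$, then
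$$
\|c\|\leq-\Delta(H)-\langle e(\xi),c\rangle+2m+2q .
$$
\end{proposition}

\begin{proof}
Let $Y_i$ be the irreducible summands, and write $c$ as a spherical class plus a sum of classes $c^i\in H_2(Y_i;\zz)$. Apply theorem \ref{taut} to each pair $(Y_i,c^i)$. Attach Weinstein 1-handles to the boundaries $\{1\}\times Y_i$ and to a standard 4-ball, so as to get a weak filling $W$ with $\partial W=Y\sqcup\bigsqcup_i(-Y_i)$. Spherical classes of $Y$ vanish in $W$, hence
\begin{equation}\label{chern}
-\langle c_1(W),c\rangle=\sum\|c^i\|\geq\|c\| .
\end{equation}

By the hypothesis on $L$, it is homologous in $W$ to a link in $\partial W\setminus Y$. Identify a collar of $Y$ in $W$ with $[0,2]\times Y$, the boundary being $\{2\}\times Y$. Fix an embedded surface outside the collar, bounded by $\{0\}\times L$ and by a link in $\partial W\setminus Y$ positively transverse to $\zeta$. In $[1,2]\times Y$ fix the trace of an isotopy from $L$ to a link positively transverse to $\zeta$, and a disjoint disc bounded by a transverse unknot. Insert $k$ consecutive copies of $H$ in $[0,1]\times Y$. We get an immersed surface $\Sigma_k$ with at most $kq+A$ components, where $A$ denotes numbers independent of $k$. Its clusters have total size $km$, and
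\begin{equation}\label{growth}
\Delta_W(\Sigma_k)=k\big(\Delta(H)+\langle e(\xi),c\rangle-\langle c_1(W),c\rangle\big)+A .
\end{equation}

We now move the clusters to the boundary. Join a cluster of size $j$ to $\partial W$ by an arc that avoids the surface and the other clusters. Remove the cluster and a thin neighborhood of the arc. The remaining manifold is carried back onto $W$ by an isotopy that is fixed near the old boundary of the surface. The surface has lost $j$ discs, and has a new boundary link inside a 3-ball of $\partial W$. This link is the mirror image, with reversed orientation, of the link of the cluster. It is again the closure of a pure braid with $j$ strands. Isotope it to a transverse closed braid in a Darboux ball. Each component is a closed braid with one strand, so its self-linking number is $-1$.

Along the new link, take for $v$ a trivialization of $\zeta$ over the ball. The term $c_1$ is then unchanged. Each removed disc was embedded in a 4-ball, so its normal Euler number relative to the Seifert framing was zero. Since $v$ has framing $-1$ on each component, the term $e(\nn,v)$ decreases by $j$. So does $\chi$. Thus $\Delta_W$ decreases by exactly $2j$, whatever the number of double points in the cluster.

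Once all the clusters are removed, the surface is embedded and its number of components has not changed. Theorem \ref{benn} gives $\Delta_W(\Sigma_k)-2km\leq2kq+A$. Substitute (\ref{growth}), divide by $k$, let $k\to\infty$, and use (\ref{chern}).
\end{proof}

\begin{proof}[Proof of theorem \ref{C}]
By homogeneity and continuity it suffices to prove $\|[\theta]\|\leq Cd$ when $[\theta]$ is rational and $|\theta(X)|<1$. We keep the same notation for objects on $M$ and their lifts to $Y$.

The Thurston norm is multiplicative under finite covers \cite[Corollary 6.13]{Ga}, so we may replace $Y$ by a further finite cover. Each closed irreducible 3-manifold is finitely covered by $\sss^3$ or by an irreducible manifold with $b_1>0$ \cite{Ag,AFW}. Using the product of the corresponding finite quotients of the free factors of $\pi_1(Y)$, we may assume that $Y$ is as in proposition \ref{stack}.

{\bf Case I: $d\alpha=0$.} The closed forms $\alpha\pm\theta$ are positive on $X$, so their kernels are homotopic to $\xi$. If $Y=\sss^1\times\sss^2$ the norm vanishes. Otherwise $\|[\alpha\pm\theta]\|=-\int_Y(\alpha\pm\theta)\wedge\kappa$ by \cite{Th}. The triangle inequality gives $\|[\theta]\|\leq d\,|\int_M\alpha\wedge\kappa|$.

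{\bf Case II: $d\alpha\neq0$.} Apply proposition \ref{approx} on $M$. For large $n$, proposition \ref{return} gives a cobordism of complexity $O(n)$ from $L_n^+$ to $L_n^-$. Its preimage $G$ in $[0,1]\times Y$ has complexity $O(nd)$.

Let $Y_n$ be the induced cover of $M_n$. For large $n$ the closed forms $\eta_n\pm n\theta$ on $Y_n$ have integer periods and are positive on $X_n$. They agree with $\eta_n$ on the meridians. They therefore define fibrations over the circle whose fibers $F_\pm$ are connected and meet each meridian once, transversally. We regard $F_\pm$ as surfaces embedded in $Y$ and cooriented by $X_n$ in their interior. Both have boundary $L_n^+-L_n^-$.

Take a function $F_\pm\to[0,1]$ equal to $0$ exactly on $L_n^-$ and to $1$ exactly on $L_n^+$. Its graph, made vertical near the ends, is an embedded cobordism from $L_n^-$ to $L_n^+$, which we still call $F_\pm$. We claim that $\Delta(F_\pm)=0$. Let $v$ be the framing of the boundary given by the inward direction of the surface in $Y$. The normal to the surface in $Y$ gives a nowhere zero section of $\nn F_\pm$, homotopic to $v$ on the boundary. Hence $e(\nn F_\pm,v)=0$. In the interior, projection along $X_n$ identifies the oriented tangent plane with $\xi$. Near the boundary it takes an inward vector field to a section that extends to $v$. The Poincar\'e--Hopf formula gives $e(\xi|_{F_\pm},v)=\chi(F_\pm)$, which proves the claim.

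Let $H_\pm$ be $F_\pm$ followed by $G$, and let $c_\pm$ be the class of its projection. For every closed 2-form $\omega$ on $Y$,
$$
\langle[\omega],c_\pm\rangle=\int_{Y_n}(\eta_n\pm n\theta)\wedge\omega+\int_G\omega .
$$
Thus $c_+-c_-$ is dual to $2n[\theta]$. By proposition \ref{approx}(iv), $\langle e(\xi),c_++c_-\rangle=O(nd)$. Applying proposition \ref{stack} to $H_+$ and $H_-$ we get
$$
2n\|[\theta]\|\leq\|c_+\|+\|c_-\|\leq-\langle e(\xi),c_++c_-\rangle+O(nd)=O(nd).
$$
How large $n$ must be depends on $\theta$, but the implied constant depends neither on $\theta$ nor on $Y$. Dividing by $n$ finishes the proof.
\end{proof}

\section{Existence of exponentially many periodic orbits}\label{sorbits}

A $C^\infty$ flow on a closed manifold has a measure of maximal entropy \cite{Ne}. Y. Lima and O. Sarig \cite{LS} proved that a non singular smooth flow on a closed 3-manifold with entropy $h>0$ and with such a measure has at least $c\,e^{hT}/T$ periodic orbits of period at most $T$, for large $T$. So we only have to prove that the entropy is positive.

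\subsection{The $C^\infty$ case}

Let $M$ be closed and not a graph manifold. By \cite{Ag} there is a closed hyperbolic 3-manifold $N$ whose fundamental group surjects onto the free group of rank two. Let $R$ be a wedge of two circles of length one. Choose Lipschitz maps $g:N\to R$ and $j:R\to N$ with $g\circ j$ homotopic to the identity. Since $M$ has positive simplicial volume, a theorem of H. Sun \cite[Theorem 1.2]{Sun} gives a finite cover $M_1\to M$ and a smooth map $F:M_1\to N$ of degree one.

Given a vector field on $M$, consider an orbit segment of duration $T$ of its lift to $M_1$. Take its image under $g\circ F$ and join both ends to the vertex of $R$ by shortest paths. We obtain a reduced word of length at most $\ell T+1$, where $\ell>0$ is a constant. Let $\ww_T$ be the set of all these words.

\begin{proposition}\label{words}
If $X$ is geodesible and satisfies {\rm (S)}, then
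$$
\limsup_{T\to\infty}\frac1T\log\#\ww_T>0 .
$$
\end{proposition}

We use \v{S}id\'ak's inequality \cite{Si}: for jointly Gaussian centered variables $Z_i$, the probability that $|Z_i|\leq t_i$ for all $i$ is at least the product of the individual probabilities. Its use to find a long vector subject to many linear constraints goes back to E. Gluskin \cite{Gl}.

\begin{proof}
Suppose that $\#\ww_T$ grows subexponentially, and let $\epsilon>0$. Fix $T$ so large that
$$
p=2\exp\Big(-\frac{\epsilon^2T^2}{2(\ell T+1)}\Big)\qquad\text{satisfies}\qquad p\,\#\ww_T\leq\frac12 .
$$
Free groups are residually finite, so there is a connected finite cover $\Gamma\to R$ with no cycle of length at most $\ell T+1$. Let $d$ be its degree. Pulling back, we get covers $\tilde N\to N$ and $Y\to M_1$ of degree $d$, and maps $\tilde g:\tilde N\to\Gamma$, $\tilde\jmath:\Gamma\to\tilde N$ and $\tilde F:Y\to\tilde N$. The covers are connected because $g$ and $F$ are surjective on fundamental groups, and $\tilde F$ has degree one.

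{\bf A random class.} Identify both the 1-chains and the 1-cochains of $\Gamma$ with the Euclidean space $\rr^{2d}$. Let $x$ be a standard Gaussian vector in the subspace of cycles, which has dimension $d+1$. Each coordinate $x_e$ has variance at most one, so $|x_e|\leq1$ with probability at least $0.68$. Each word of $\ww_T$ has $d$ lifts $b$ to $\Gamma$. These are embedded paths, so $\langle x,b\rangle$ has variance at most $\ell T+1$, and $|\langle x,b\rangle|\leq\epsilon T$ with probability at least $1-p$. All these inequalities hold together with probability at least
$$
(0.68)^{2d}(1-p)^{d\,\#\ww_T}\geq(0.68^2/2)^d>5^{-d}.
$$
On the other hand, the probability that $|x|^2\leq d/100$ is at most
$$
e^{d/2}\,\mathbb E\big(e^{-50|x|^2}\big)\leq(e/101)^{d/2}<5^{-d}.
$$
So there is a cycle $x$ such that, for all $e$ and $b$,
\begin{equation}\label{x}
|x_e|\leq1,\qquad|\langle x,b\rangle|\leq\epsilon T,\qquad|x|^2>d/100 .
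\end{equation}
Regard $x$ as a cochain, and let $\varphi\in H^1(Y;\rr)$ be its pullback by $\tilde g\circ\tilde F$.

{\bf Upper bound for $\|\varphi\|$.} Let $\theta_0$ be a closed form representing $\varphi$. Cut an orbit segment of duration $kT$ into $k$ equal pieces. By (\ref{x}), the integral of $\theta_0$ over it has absolute value at most $k\epsilon T$ plus a constant independent of the segment. For large $k$, the representative $\theta=\frac1{kT}\int_0^{kT}\phi_t^*\theta_0\,dt$ satisfies $|\theta(X)|\leq2\epsilon$. Theorem \ref{C} gives $\|\varphi\|\leq C_1\epsilon d$, with $C_1$ independent of $\epsilon$ and $\Gamma$.

{\bf Lower bound for $\|\varphi\|$.} The cycle $\tilde\jmath_*x$ is a combination of the lifts of two fixed paths, with coefficients in $[-1,1]$. Smooth it by the lift of a fixed de Rham regularization operator of $N$. We get a closed 2-form $\Omega$ on $\tilde N$, dual to this cycle, with $|\Omega|\leq C_2$ and $C_2$ independent of $\Gamma$ and $x$. Since $\tilde F$ has degree one,
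$$
\langle\varphi\cup[\tilde F^*\Omega],[Y]\rangle=|x|^2 .
$$
Spheres and tori mapped to $\tilde N$ are null-homologous. By straightening a triangulation with one vertex, a map to $\tilde N$ from a closed connected surface $\Sigma$ with $\chi(\Sigma)<0$ is homotopic to one of area at most $3\pi|\chi(\Sigma)|$. Hence $|\langle[\tilde F^*\Omega],c\rangle|\leq3\pi C_2\|c\|$ for every integral class $c\in H_2(Y)$, and then for every real class. It follows that $d/100<3\pi C_2\|\varphi\|$.

The two bounds are incompatible when $\epsilon$ is small.
\end{proof}

\begin{lemma}\label{entropy}
If the flow has zero entropy on a compact invariant set $K\subset M$, the number of words of $\ww_T$ given by orbits over $K$ grows subexponentially.
\end{lemma}

\begin{proof}
The entropy is also zero on the preimage of $K$ in $M_1$. So, for any $\delta>0$, every orbit segment of duration $T$ over $K$ stays $\delta$-close to one of subexponentially many segments. For small $\delta$, the words of two $\delta$-close segments differ by at most one letter at each end.
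\end{proof}

Taking $K=M$, we conclude that a geodesible vector field on $M$ that satisfies (S) has positive entropy. In particular, theorem \ref{A} holds when every embedded sphere separates.

\subsection{The real analytic case}

\begin{proof}[End of the proof of theorem \ref{A}]
Let $X$ be real analytic, and suppose that its entropy is zero. Take $\mu$ analytic, so that $f$ is analytic. By the previous case (S) fails, so $f$ changes sign. We will modify $M$ and $X$ to obtain (S).

By the \L{}ojasiewicz inequality \cite{Lo}, there are $a>0$ and $0<b<1$ such that $|\nabla f|\geq a|f|^b$ near $\{f=0\}$. Also $|Xf|\leq C|f|$. For small $c>0$ it follows that all values in $[-c,c]\setminus\{0\}$ are regular, and that $X$ is nowhere normal to the levels $S_\pm=\{f=\pm c\}$. The tangential part of $X$ shows that $S_\pm$ are unions of tori. The projection of the normal along $X$ shows that $\xi$ is trivial over them. The gradient lines of $f$ identify $\{0<\pm f\leq c\}$ with $S_\pm\times(0,c]$, and they have bounded length.

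Put $E_+=\{f\geq-c\}$, $E_-=\{f\leq c\}$ and $E_0=E_+\cap E_-$. The closed manifold $E_+\cup_{S_-}(-E_0)\cup_{S_+}E_-$ maps to $M$ with degree one, so its simplicial volume is positive. Hence some component $E$ of $E_+$, $E_0$ or $E_-$ is not a graph manifold. The roles of the two signs are symmetric, and we assume that $E$ is a component of $E_+$ or of $E_0$.

Fill the boundary of $E$ with solid tori to get a closed manifold $M'$. We can choose the slopes so that $M'$ is not a graph manifold, and so that each prime summand of $E$ with boundary becomes irreducible. Indeed, for generic long slopes hyperbolic pieces stay hyperbolic by Thurston's Dehn filling theorem, and Seifert pieces stay Seifert, with incompressible boundary or, if they become closed, with non zero Euler number. The spherical classes of $M'$ are then generated by spheres in $E$.

Since $\xi$ is trivial on each boundary torus, it extends as a cooriented plane field over the solid tori. A plane field that is contact near a closed set is homotopic, relative to that set, to a contact structure of the same sign \cite[Theorem 1.1]{BEM}. So $\alpha|_E$ extends to a $C^\infty$ form that is contact on the solid tori. Its Reeb field extends $X|_E$ to a geodesible vector field $X'$ on $M'$.

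Let $O$ be the union of the solid tori with the adjacent components of $\{0<|f|\leq c\}$. It is a finite union of open solid tori, each a component of the set $U_+$ or $U_-$ of $X'$. Thus $O$ is invariant, and it contains all of $U_-$. By Poincar\'e recurrence and the ergodic theorem, the class $\varrho$ of $X'$ is an average of limits of normalized classes of loops in $U_-$. It is therefore a combination of the cores of the solid tori. These do not meet $E$, so $X'$ satisfies (S).

We now count the words $\ww_T$ of $(M',X')$. On the compact invariant set $M'\setminus O$ the flow is a restriction of the flow of $X$. By lemma \ref{entropy} this set gives subexponentially many words. The preimage of $O$ in the finite cover of $M'$ has finitely many components. Each has cyclic fundamental group, and its points are joined to a base point inside it by paths of bounded length. The words given by one component thus have the form $w_1u^kw_2$, with $u$ fixed and $w_1,w_2$ in a finite set. Only $O(T)$ such words have length at most $\ell T+1$. So $\#\ww_T$ grows subexponentially, which contradicts proposition \ref{words}.
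\end{proof}

\subsection{Links of periodic orbits}

\begin{proof}[Proof of theorem \ref{B}(ii)]
Some prime summand $E$ of the exterior of $P$ is not a graph manifold. Discard the components of $P$ whose tori are not in $\partial E$. The exterior becomes $E\#M''$, where $M''$ is a closed connected summand of $M$. If no component is left, theorem \ref{A} applies to $M$. Otherwise $E$ is irreducible with non empty incompressible boundary.

Near each component of $P$ take coordinates $(s,z)\in\sss^1\times\dd^2$, analytic if $X$ is, and write $z=re^{i\psi}$. Blow up $P$, and glue two copies of the result by $(s,\psi)\mapsto(s,\psi+\pi)$. We get a closed manifold $\hat M$, with coordinates $(s,\psi,r)$, $-1<r<1$, near the gluing tori, and a smooth map $\hat M\to M$. Let $Z(s,z)$ be the $z$-component of $X$. It vanishes on $P$, so the equations
$$
\dot r=\operatorname{Re}(e^{-i\psi}Z),\qquad\dot\psi=r^{-1}\operatorname{Im}(e^{-i\psi}Z)
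$$
are smooth across $r=0$. Thus $X$ lifts to a vector field $\hat X$, which satisfies (\ref{geod}) with the pullback of $\alpha$. Both are analytic if $X$ and $\alpha$ are.

We have $\hat M=(E\cup_\partial-E)\#M''\#(-M'')$. The first summand is irreducible and has a hyperbolic piece. If every embedded sphere in $M$ separates, the same holds in $M''$ and in $\hat M$. By theorem \ref{A}, $\hat X$ has an ergodic measure of positive entropy. On the gluing tori the flow is a suspension of circle diffeomorphisms, which have zero entropy. The measure is therefore carried by one of the two copies of $M\setminus P$, and $X$ has positive entropy.
\end{proof}

We end with what the argument leaves out. We have not proved theorem \ref{A} for every $C^\infty$ geodesible vector field on every closed manifold that is not a graph manifold. In the remaining case $X$ is not analytic, $\alpha\wedge d\alpha$ changes sign, and $\varrho$ has non zero intersection with a non separating sphere. The links $L_n^\pm$ then cross that sphere algebraically, and proposition \ref{stack} does not apply. We expect the conclusion to hold in this case as well.

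\end{document}
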